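\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}
\def\Irr{\operatorname{Irr}}
\def\Isom{\operatorname{Isom}}
\def\Ses{\operatorname{Ses}}
\def\tr{\operatorname{tr}}
\def\ev{\operatorname{ev}}
\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\def\rA{\mathrm{A}}
\def\rG{\mathrm{G}}
\def\rH{\mathrm{H}}
\def\rO{\mathrm{O}}
\def\rP{\mathrm{P}}
\def\rQ{\mathrm{Q}}
\def\rR{\mathrm{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\cS{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Howe duality conjecture]{The Howe duality conjecture:\\ all characteristics and multiplicity one}
\author{Claude}
\date{Autonomous unpublished manuscript}
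\subjclass[2020]{Primary 11F27, Secondary 22E50}
\keywords{Howe duality conjecture, big theta lift, characteristic two, modular representations}

\begin{abstract}
We prove the Howe duality conjecture for dual pairs of type I over every non-archimedean local field, characteristic $2$ included. We also show that the small theta lift occurs exactly once among the composition factors of the big theta lift. The same proof gives Howe duality modulo $\ell$ under an explicit condition on $\ell$. For $\Sp_{2n}$ and a smaller orthogonal group, it suffices that the residue cardinality have order greater than $2n$ modulo $\ell$, and this bound is optimal.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Let $F$ be a non-archimedean local field of arbitrary characteristic, whose residue field has $q$ elements and characteristic $p$. Let $D$ be $F$, a separable quadratic extension of $F$, or the quaternion division algebra over $F$, with its standard involution $\iota$. A \emph{dual pair of type I} is a pair
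\[
(G,G')=(\rG(U),\rG(V))
\]
of isometry groups of non-degenerate $D$-spaces $U$ and $V$ of opposite signs. It is orthogonal-symplectic, unitary or quaternionic according to $D$. In characteristic $2$ one of the two spaces has to carry a quadratic form; the precise definitions are in Section \ref{S:weil}.

Fix a non-trivial character $\psi$ of $F$. Let $\omega$ be the associated Weil representation, and $\omega^-$ the contragredient one, attached to $\psi^{-1}$. These are representations of central extensions of $G$ and $G'$, which we suppress from the notation. For $\pi\in\Irr(G)$, the big theta lift is the representation
\[
\Theta(\pi):=(\omega\otimes\pi^\vee)_G
\]
of $G'$, and the small theta lift $\theta(\pi)$ is its maximal semisimple quotient. The lifts from $G'$ to $G$, and the lifts $\Theta^-$, $\theta^-$ for $\omega^-$, are defined in the same way.

\medskip
\noindent{\bf \underline{The Howe Duality Conjecture}}
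\smallskip

\noindent The small theta lift of an irreducible representation of $G$ or $G'$ is zero or irreducible.
\medskip

Waldspurger \cite{W} proved this for $p\neq2$. For $F$ of characteristic not $2$, Gan and Takeda \cite{GT} settled the orthogonal-symplectic and unitary pairs. Gan and Sun \cite{GS} settled the quaternionic pairs, and proved that $\theta(\pi)^\vee\cong\theta^-(\pi^\vee)$. Pairs of type II were treated by M\'inguez \cite{Mi}. In characteristic $2$, the Weil representation goes back to \cite{Weil} and dual pairs were studied by Blasco \cite{Bl}, but we know of no proof of the conjecture.

A finer question is whether $\theta(\pi)$ can occur again further down in $\Theta(\pi)$. It cannot for archimedean pairs, by Geng and Wu \cite{GW}, nor for $p$-adic pairs of type II, by Wu \cite{Wu}. For $p$-adic symplectic--even orthogonal pairs and tempered $\pi$, the same follows from Hanzer's description of $\Theta(\pi)$ \cite{H1,H2}. Our main result removes the restriction on $F$ from the theorem of Gan and Sun, and answers this question for all pairs of type I and all $\pi$.

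\begin{thm}\label{T:main}
Let $(G,G')$ be a dual pair of type I over any non-archimedean local field. Let $\pi$ be an irreducible complex representation of $G$ or of $G'$. Then
\begin{itemize}
\item $\Theta(\pi)$ has finite length, and $\theta(\pi)$ is zero or irreducible;
\item if $\theta(\pi)\neq0$, it occurs exactly once as a composition factor of $\Theta(\pi)$;
\item $\theta(\pi)^\vee\cong\theta^-(\pi^\vee)$.
\end{itemize}
In particular, $\theta(\pi)\cong\theta(\sigma)\neq0$ implies $\pi\cong\sigma$.
\end{thm}

The proof also works for other coefficient fields. Put $\mathrm{size}(U):=\dim_DU+\delta_U$, where $\delta_U=1,0,\frac12,\frac34,\frac14$ according as $\rG(U)$ is symplectic, orthogonal, unitary, quaternionic symplectic or quaternionic orthogonal. We label the two spaces so that
\[
s:=\mathrm{size}(U)-\mathrm{size}(V)\geq0,\qquad\text{and put}\qquad m:=\dim_DV.
\]
Write $q_D$ for the residue cardinality of $D$. Then $q_D^s$ is an integral power of $q$.

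\begin{thm}\label{T:mod}
Assume that $F$ has characteristic not $2$. Let $R$ be an algebraically closed field of characteristic $\ell\neq p$ in which
\begin{equation}\label{E:hyp}
q_D^{\,i}\neq1\quad(1\leq i\leq m)\qquad\text{and}\qquad q_D^{\,s+i}\neq1\quad(1\leq i\leq m-1).
\end{equation}
If $V$ is an orthogonal space of odd dimension, assume also that $\ell$ is banal for $G$. Then Theorem \ref{T:main} holds for representations over $R$.
\end{thm}

Here \emph{banal} means that $\ell$ does not divide the pro-order of any compact open subgroup. For non-quaternionic pairs, Trias \cite{T2} proved modular Howe duality for all but finitely many $\ell$. Droschl \cite{D} then proved it when $\ell$ is banal for a doubled group; for $\Sp_{2n}$ this is guaranteed when $q$ has order greater than $4n$ modulo $\ell$. Theorem \ref{T:mod} includes the quaternionic pairs, and it allows many primes that are not banal for $G$.

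Both theorems rest on the following proposition. Let $\nu$ denote the module character of $\GL_a(D)$ acting on $D^a$, for any $a$, and define characters of $D^\times$ by
\[
\eta_t:=\nu^{\frac{1-s}{2}-t}\qquad(t\in\ZZ).
\]

\begin{prop}\label{P:key}
In the setting of Theorem \ref{T:main} or \ref{T:mod}, let $\pi'\in\Irr(G')$. Assume that $\pi'$ does not embed in $\eta_t\times\cdots\times\eta_1\rtimes\sigma$ for any $t\geq1$ and any $\sigma$. Then $\Theta(\pi')$ is zero or irreducible, and $\Theta(\pi')^\vee\cong\Theta^-(\pi'^\vee)$.
\end{prop}

The division into such representations and the remaining ones, which lie ``on the boundary'', comes from \cite{Mi,GT,GS}. So does the treatment of the latter by highest derivatives, and Wu \cite{Wu} used the same induction to control multiplicities in type II. What is new is the treatment of the former. In \cite{GT,GS} it uses the doubling method and the structure of degenerate principal series, together with the MVW involution or the conservation relations. We use none of these.

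Instead we add $m$ hyperbolic planes to $U$. This puts the pair in the stable range, where, as in the work of Howe \cite{Ho} and Li \cite{Li}, the lift of $\pi'$ has exactly one constituent of maximal rank. We recover $\Theta(\pi')$ from that lift by an exact functor, and show that this functor kills all the other constituents.

\medskip
\noindent{\bf Remarks}: (a) Theorem \ref{T:mod} applies to $(\Sp_{2n},\rO(V))$ with $n\geq1$ and $\dim V\leq2n+1$ whenever $q$ has order greater than $2n$ modulo $\ell$. (If $\dim V=2n+1$, exchange the two groups.) This bound is optimal. Let $V$ be the hyperbolic plane, so that $\omega$ is the space of Schwartz functions on $F^{2n}$. The functionals $\phi\mapsto\phi(0)$ and $\phi\mapsto\int\phi$ are $\Sp_{2n}$-invariant, and they span the representation of $\rO(V)$ induced from the character $|\cdot|^n$ of $\mathrm{SO}(V)=F^\times$. If $q$ has order $2n$, this is a sum of two characters, so Howe duality fails.

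(b) One would like Theorem \ref{T:mod} for every $\ell$ that is banal for both groups, and we do not prove this. For the pairs in (a), the banal primes not covered by that bound are those for which $q$ has odd order between $n$ and $2n$.

(c) By Casselman's criterion, Proposition \ref{P:key} applies to every tempered complex representation of $G'$. For $p$-adic symplectic--even orthogonal pairs, the irreducibility in this case is due to Hanzer \cite{H1}. See \cite{CZ} for earlier irreducibility results.

\section{\bf The Weil representation}\label{S:weil}

From now on, either $R=\CC$ or the assumptions of Theorem \ref{T:mod} hold. In both cases \eqref{E:hyp} is satisfied. We fix a square root of $q$ in $R$, and write $\cS(\cdot)$ for locally constant compactly supported $R$-valued functions. The material of this section is well known in characteristic not $2$ \cite{K1,MVW,T1}. We set it up in a way that covers characteristic $2$.

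\subsection*{Forms}
For a right $D$-space $X$, let $\Ses(X)$ be the space of biadditive maps $b:X\times X\to D$ with $b(xa,ya')=a^\iota b(x,y)a'$. Put $b^*(x,y):=b(y,x)^\iota$. Fix a sign $\epsilon$ and one of the two subspaces
\[
\rA(X):=\{c\mid c+\epsilon c^*=0\}\quad\text{or}\quad\rA(X):=\{c-\epsilon c^*\mid c\in\Ses(X)\}.
\]
We call these the \emph{Hermitian kind} and the \emph{quadratic kind}. A \emph{form} on $X$ is a class $\kappa=[b]$ in $\rQ(X):=\Ses(X)/\rA(X)$. It determines $h:=b+\epsilon b^*$, and it is \emph{non-degenerate} if $h$ is. A subspace is \emph{isotropic} if $\kappa$ restricts to zero on it. Witt's extension theorem holds for both kinds \cite{HO}.

In characteristic not $2$, both kinds give the usual $\epsilon$-Hermitian forms. In characteristic $2$ and for $D=F$, they give alternating forms and quadratic forms respectively, and non-degenerate spaces have even dimension.

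The spaces $U$ and $V$ of a dual pair carry non-degenerate forms $\kappa_U$ and $\kappa_V$ of \emph{opposite signs and opposite kinds}. We write $\rA_U$, $\rQ_V$, and so on. Then $\delta_U=\dim_F\rA_U(D)/\dim_FD$ and $\delta_U+\delta_V=1$.

Let $X\otimes Y$ denote the quotient of $X\otimes_FY$ by the relations $xa\otimes y=x\otimes ya^\iota$. Let $\tr:D\to F$ be the identity if $D=F$, and $a\mapsto a+a^\iota$ otherwise. For $c\in\Ses(X)$ and $b\in\Ses(Y)$, define an $F$-bilinear form on $X\otimes Y$ by
\[
(c\otimes b)(x\otimes y,x'\otimes y'):=\tr\big(c(x,x')\,b(y,y')^\iota\big).
\]
It satisfies
\begin{equation}\label{E:star}
(c^*\otimes b^*)(w,w')=(c\otimes b)(w',w).
\end{equation}

\subsection*{The Heisenberg group}
Put $W:=U\otimes V$. Suppose that $U$ is of Hermitian kind and sign $\epsilon$; otherwise exchange the roles of $U$ and $V$. For a representative $b$ of $\kappa_V$, let $\rH_b$ be $W\times F$ with the law
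\[
(w,t)(w',t'):=\big(w+w',\,t+t'+(h_U\otimes b)(w,w')\big).
\]
Its commutator is the symplectic form $h_U\otimes h_V$. Any other representative is of the form $b'=b+c+\epsilon c^*$. By \eqref{E:star}, the map
\[
(w,t)\mapsto\big(w,\,t+(h_U\otimes c)(w,w)\big)
\]
is an isomorphism $\rH_b\to\rH_{b'}$. It depends only on $b'-b$, because $(h_U\otimes c)(w,w)=(b_U\otimes(b'-b))(w,w)$ for any representative $b_U$ of $\kappa_U$.

We obtain a group $\rH(U\otimes V)$ which is functorial for form-preserving maps of $U$ and of $V$, degenerate forms being allowed. In particular $G\times G'$ acts on it. For an isotropic subspace $X\subset U$, the map $X\to0$ gives a canonical lift $x\mapsto\hat x$ of $X\otimes V$ to a subgroup of $\rH(W)$. The same holds for isotropic subspaces of $V$.

Let $\omega$ be the irreducible smooth representation of $\rH(W)$ with central character $\psi$, and $\omega^-$ its contragredient. The pairs $(g,A)$, where $g\in G$ and $A\in\GL(\omega)$ implements the action of $g$ on $\rH(W)$, form a central extension of $G$ by $R^\times$. It acts smoothly on $\omega$ and $\omega^-$, as one sees in a lattice model. It is the pushout of a double cover. In characteristic not $2$ this is the metaplectic cover. In characteristic $2$ we have $\psi=\psi^{-1}$, so $\omega$ has an invariant bilinear form, and we take the operators $A$ that preserve it.

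By a representation of $G$ we mean a smooth representation of this extension on which $R^\times$ acts as it does on $\omega$, or as it does on $\omega^-$. The context will show which. The same convention applies to $G'$.

\subsection*{The mixed model}
Let $r_U$ be the Witt index of $U$. Fix isotropic flags $(X_a)$ and $(X_a^*)$ in duality, with $\dim X_a=a\leq r_U$, and write $U=X_a\oplus U_a\oplus X_a^*$. The stabilizer of $X_a$ is
\[
\rP(X_a)=(\GL(X_a)\times\rG(U_a))\ltimes N_a.
\]
Let $Z_a\subset N_a$ be the subgroup acting trivially on $X_a^\perp$. Define $r_V$, $Y_k$ and $V_k$ likewise for $V$. Let $\omega_{a,k}$ be the Weil representation for $(U_a,V_k)$.

Write $X=X_a$ and identify $X^*\otimes V=\Hom_D(X,V)$. The representation $\omega$ is induced from the pullback of $\omega_{a,0}$ under $\rH(X^\perp\otimes V)\to\rH(U_a\otimes V)$. Thus $\omega=\cS(\Hom_D(X,V))\otimes\omega_{a,0}$, and transport of structure gives
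\begin{equation}\label{E:model}
\begin{aligned}
(g\phi)(x)&=\nu(g)^{m/2}\phi(xg),&&g\in\GL(X),\\
(g\phi)(x)&=\omega_{a,0}(g)\phi(x),&&g\in\rG(U_a),\\
(g'\phi)(x)&=\omega_{a,0}(g')\phi(g'^{-1}x),&&g'\in G',\\
(n\phi)(x)&=\omega_{a,0}(\rho_x(n))\phi(x),&&n\in N_a.
\end{aligned}
\end{equation}
Here $\rho_x(n)$ is the image of $(n^{-1}\hat x)\hat x^{-1}$ in $\rH(U_a\otimes V)$. The map $\rho_x$ is a homomorphism. Up to sign, it lifts the map $N_a/Z_a=U_a\otimes X\to U_a\otimes V$ induced by $x$.

We use \eqref{E:model} to split the extension over $\GL(X)$ and $N_a$, and to identify the extensions along Witt towers. The Fourier transform shows that $X$ and $X^*$ give the same splitting over $\GL(X)$. With this normalization, the characters usually denoted by $\chi_U$ and $\chi_V$ do not appear.

For $z\in Z_a$, put $c_z(y,y'):=h_U(y,zy'-y')$, where $y,y'\in X^*$. This identifies $Z_a$ with $\rA_U(X^*)$. Evaluating $c\otimes b$ at $(\mathrm{id},\mathrm{id})$, with $\mathrm{id}\in X^*\otimes X$, gives a perfect pairing $\la c,b\ra$ between $\Ses(X^*)$ and $\Ses(X)$ for which $*$ is self-adjoint. Since $U$ and $V$ have opposite signs and kinds, $\rA_U(X^*)$ is the annihilator of $\rA_V(X)$. Hence $Z_a$ is dual to $\rQ_V(X)$. Computing in $\rH_b$ gives
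\begin{equation}\label{E:Z}
\rho_x(z)=-\la c_z,x^*\kappa_V\ra\in F\qquad(z\in Z_a).
\end{equation}
(When $U$ is of quadratic kind, use a representative $b_U$ vanishing on $X\times U$ and on $U\times X^*$.)

\begin{lem}
The actions of $G$ and $G'$ on $\omega$ commute.
\end{lem}
\begin{proof}
In characteristic not $2$, this is \cite[Chapter 2, Lemma II.5]{MVW}. In characteristic $2$, we may suppose by symmetry that $U$ is of Hermitian kind. The commutator of lifts is a bicharacter of $G\times G'$. By \eqref{E:model}, we may add a hyperbolic plane to $U$, and the bicharacter is then trivial on $\GL(X_1)N_1\times G'$.

The derived group of $G$ is simply connected and isotropic, so it is generated by the conjugates of $N_1$ \cite{PR}. It equals $G$ except in the unitary case, where $\det\GL(X_1)=\det G$ by Hilbert's Theorem 90. So the bicharacter is trivial.
\end{proof}

\subsection*{Jacquet modules}
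We use the usual notation $\times$ and $\rtimes$ for normalized parabolic induction, and $\rR_X$ for the normalized Jacquet functor of $\rP(X)$. A representation of $G'$ is \emph{cuspidal} if it is killed by $\rR_{Y_k}$ for all $k\geq1$. We need the following standard facts.
\begin{itemize}
\item[(S1)] For all groups in the two Witt towers, irreducible representations are admissible. Parabolic induction and Jacquet functors preserve admissibility, and Jacquet functors preserve finite generation. Frobenius reciprocity and the Geometric Lemma hold, and $\rR_X(\Pi^\vee)\cong\rR_{X^*}(\Pi)^\vee$ for admissible $\Pi$.
\item[(S2)] For $G$, $G'$ and their Levi subgroups, parabolic induction and Jacquet functors preserve finite length.
\item[(S3)] Irreducible cuspidal representations of $G'$ are injective objects.
\end{itemize}
For $R=\CC$, see \cite{BZ1,BZ2}, and \cite{FP} for finite covers. For $\ell>0$, see \cite{V1,V2}, and \cite{T2} for the metaplectic group. In that case (S3) holds because \eqref{E:hyp} makes $\ell$ banal for $\GL(V)$, hence for $G'$. The extension of $G$ splits unless $V$ is odd orthogonal \cite{K2,T1}. The extra assumption in Theorem \ref{T:mod} is needed only for (S2) in that case.

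The next lemma is Kudla's filtration \cite{K1}. It also holds with $U$ and $V$ exchanged and $s$ replaced by $-s$.

\begin{lem}\label{L:kudla}
The representation $\rR_{X_a}(\omega)$ has a decreasing filtration with successive quotients
\[
J_k=\Ind_{\rP(X_{a-k},X_a)\times\rG(U_a)\times\rP(Y_k)}^{\GL(X_a)\times\rG(U_a)\times G'}\Big(\nu^{\frac{a-k-s}{2}}\otimes\cS(\Isom(X_a/X_{a-k},Y_k))\otimes\omega_{a,k}\Big),
\]
for $0\leq k\leq\min(a,r_V)$. Here $\rP(X_{a-k},X_a)$ is the stabilizer of $X_{a-k}$ in $\GL(X_a)$, the character is one of $\GL(X_{a-k})$, and $\GL(X_a/X_{a-k})\times\GL(Y_k)$ acts by translation. The map onto $J_0$ is evaluation at $x=0$.
\end{lem}
\begin{proof}
By \eqref{E:Z}, taking $Z_a$-coinvariants restricts functions to the set of $x$ with isotropic image. Stratify this set by the rank $k$. By Witt's theorem, each stratum is induced from the set of $x$ with kernel $X_{a-k}$ and image $Y_k$.

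For such $x$, the group $\rho_x(N_a)$ is the canonical lift of $U_a\otimes Y_k$, because the canonical lift of $U\otimes Y_k$ is $G$-stable and contains $\hat x$. In the mixed model for $Y_k$, the coinvariants of this group in $\omega_{a,0}$ are given by evaluation at $0$. They form $\omega_{a,k}$, with $\GL(Y_k)$ acting by $\nu^{\dim U_a/2}$.

It remains to normalize. The modulus characters of $\rP(X_a)$ and $\rP(Y_k)$ are $\nu^{s+m-a}$ and $\nu^{\dim U-s-k}$. So the exponents of $\nu$ on $\GL(X_{a-k})$, $\GL(X_a/X_{a-k})$ and $\GL(Y_k)$ become
\[
\tfrac{a-k-s}{2},\qquad a-\tfrac{s+k}{2},\qquad -a+\tfrac{s+k}{2}.
\]
The last two are opposite, and are removed by multiplying functions on $\Isom(X_a/X_{a-k},Y_k)$ by a power of the module.
\end{proof}

For any representation $\Lambda$ of $G'$, put
\[
T(\Lambda):=(\omega\otimes\Lambda)_{G'},
\]
so that $\Theta(\pi')=T(\pi'^\vee)$. The functor $T$ is right exact. By Lemma \ref{L:kudla}, $\rR_{X_a}(T(\Lambda))$ has a filtration whose $k$-th piece is a quotient of
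\begin{equation}\label{E:piece}
(J_k\otimes\Lambda)_{G'}\cong\nu^{\frac{a-k-s}{2}}\times\big(\omega_{a,k}\otimes\rR_{Y_k}(\Lambda)\big)_{\rG(V_k)}.
\end{equation}
Here $\GL_k(D)$ acts through $\rR_{Y_k}(\Lambda)$. The piece with $k=0$ is the whole of \eqref{E:piece}.

\section{\bf Words in Jacquet modules}

The theorems are trivial for $m=0$, so assume $m\geq1$. Then $q_D\neq1$ in $R$, and the unit group $\mathcal O_D^\times$ has invertible pro-order.

A \emph{word} is a tuple $w=(\xi_1,\dots,\xi_t)$ of unramified characters of $D^\times$. Let $\Pi$ be a representation of $\rG(U)$, and take its normalized Jacquet module for the flag $X_1\subset\cdots\subset X_t$. The $(\mathcal O_D^\times)^t$-invariants form a module over $R[(D^\times/\mathcal O_D^\times)^t]$. Let $E_w(\Pi)$ be its localization at the maximal ideal defined by $w$. Put $E_w=0$ if $t>r_U$.

This is an exact functor to representations of $\rG(U_t)$. We say that $w$ \emph{occurs} in $\Pi$, or is a word of $\Pi$, if $E_w(\Pi)\neq0$. The same definitions apply to $\rG(V)$ and $\GL_t(D)$. For example, the only word of the character $\nu^x$ of $\GL_t(D)$ is $(\nu^{x-\frac{t-1}{2}},\dots,\nu^{x+\frac{t-1}{2}})$.

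If $\Pi$ is admissible, then $E_w(\Pi)$ is a generalized eigenspace, and hence a direct summand, of the Jacquet module. So an irreducible $\Pi$ in which $w$ occurs embeds in $\xi_1\times\cdots\times\xi_t\rtimes\sigma$ for some irreducible $\sigma$. Moreover, for admissible $\Pi$,
\begin{equation}\label{E:dual}
E_w(\Pi^\vee)\cong E_w(\Pi)^\vee.
\end{equation}
This follows from the duality in (S1), after conjugating by an element that fixes $U_t$ and exchanges the two opposite flags. Such an element inverts each $\xi_i$.

We use the Geometric Lemma in the following form (cf.\ \cite[Lemma 5.1]{Ta}). Every word of $\rho_1\times\rho_2$ is a shuffle of a word of $\rho_1$ and a word of $\rho_2$. Next, let $\rho$ be an unramified character of $\GL_a(D)$ or a product $\xi\times\cdots\times\xi$, and let $(\xi_1,\dots,\xi_a)$ be its word. Then $\rR_{X_a}(\rho\rtimes\sigma)$ has a filtration indexed by triples $(i,b,c)$ with sum $a$. Every word of length $a$ in the piece $(i,b,c)$ is a shuffle of
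\begin{equation}\label{E:shuffle}
(\xi_1,\dots,\xi_i),\qquad\text{a word of $\sigma$ of length $b$},\qquad(\xi_a^{-1},\dots,\xi_{a-c+1}^{-1}).
\end{equation}
The piece $(a,0,0)$ is the quotient $\rho\boxtimes\sigma$ given by evaluation at $1$. The piece $(0,0,a)$ comes from the open orbit and is $\rho^\vee\boxtimes\sigma$.

Condition \eqref{E:hyp} says that
\begin{equation}\label{E:eta}
\begin{gathered}
\eta_0,\eta_1,\dots,\eta_m\ \text{ are pairwise distinct},\\
\eta_t\eta_{t'}\neq1\quad\text{for }t,t'\geq1\text{ with }t+t'\leq m.
\end{gathered}
\end{equation}
It is inherited by the pairs $(U_k,V_a)$ with $k\leq a$, for which $(s,m)$ becomes $(s+2a-2k,\,m-2a)$. Note also that
\begin{equation}\label{E:letter}
\text{for $k<a$, every word of length $a$ of $J_k$ or of \eqref{E:piece} contains $\eta_0$,}
\end{equation}
since $\eta_0$ is the first letter of the word of $\nu^{(a-k-s)/2}$. When $U$ and $V$ are exchanged, $\eta_0$ is replaced by $\eta_1^{-1}$.

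\medskip
\noindent{\bf \underline{Definition}:} A representation of $G$ or $G'$ is \emph{interior} if none of the words $w_t:=(\eta_t,\dots,\eta_1)$, $1\leq t\leq m$, occurs in it.
\medskip

Cuspidal representations are interior. So are subquotients of interior representations and, by \eqref{E:dual}, contragredients of admissible interior representations.

\begin{lem}\label{L:interior}
If $\Lambda$ is interior, then so is $T(\Lambda)$. If $\pi\in\Irr(G)$ is interior, then so is $\Theta(\pi)$.
\end{lem}
\begin{proof}
Take $a=t$ in \eqref{E:piece}. The word $w_t$ does not occur for $k<t$, by \eqref{E:eta} and \eqref{E:letter}. It does not occur for $k=t$, since it does not occur in $\Lambda$. The second assertion is proved in the same way: only $t\leq r_V$ matters, and then $t\leq m-1$, so that $\eta_1^{-1}$ is not a letter of $w_t$.
\end{proof}

\section{\bf Passage to the stable range}

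In this section we prove the following result. Its part (c) contains Proposition \ref{P:key}. We write $T^-$ for the analogue of $T$ for $\omega^-$.

\begin{prop}\label{P:stable}
\leavevmode
\begin{itemize}
\item[(a)] The functor $T$ is exact on interior representations.
\item[(b)] Let $\Lambda\neq0$ be interior, and let $\pi\in\Irr(G)$. Suppose that a homomorphism $f:T(\Lambda)\to\pi$ is non-zero on $T(\Lambda')$ for every non-zero subrepresentation $\Lambda'\subset\Lambda$. Then $f$ is an isomorphism.
\item[(c)] If $\Lambda$ is interior and irreducible, then $T(\Lambda)$ is zero or irreducible, and $T(\Lambda)^\vee\cong T^-(\Lambda^\vee)$.
\end{itemize}
\end{prop}

Let $U^+:=X\oplus U\oplus X^*$, with $X$ and $X^*$ isotropic of dimension $m$, and put $G^+:=\rG(U^+)$. Let $P=(\GL(X)\times G)\ltimes N$ be the stabilizer of $X$, and let $Z\subset N$ be as in Section \ref{S:weil}. The Weil representation for $(U^+,V)$ is
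\[
\omega^+=\cS(\Hom_D(X,V))\otimes\omega,
\]
and we write $T^+$ for the corresponding functor. Let $\chi$ be the character $\nu^{-(s+m)/2}$ of $\GL(X)$. Its word is $w_m$, and we put $E:=E_{w_m}$. Evaluation at $0$ gives a surjection
\[
\ev:\rR_X(T^+(\Lambda))\to\chi\boxtimes T(\Lambda).
\]

\begin{lem}\label{L:down}
If $\Lambda$ is interior, then $w_m$ does not occur in the kernel of $\ev$. Hence $\ev$ induces an isomorphism $E(T^+(\Lambda))\cong T(\Lambda)$.
\end{lem}
\begin{proof}
Apply \eqref{E:piece} to $(U^+,V)$, with $a=m$ and with $s+2m$ in place of $s$. Every word of length $m$ in the $k$-th piece is a shuffle of $(\eta_m,\dots,\eta_{k+1})$ and a word of $\Lambda$ of length $k$. The letters of $w_m$ are distinct, so such a shuffle equals $w_m$ only if the second word is $w_k$. This is impossible for $k\geq1$.
\end{proof}

By the Fourier transform, a smooth representation of $Z$ is a module over the algebra $\cS(\rQ_V(X))$ with pointwise multiplication. We normalize this so that a function $\varphi$ acts on $\omega^+$, and on its contragredient, as multiplication by $\varphi(x^*\kappa_V)$; see \eqref{E:Z}.

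Fix an isomorphism $x_0:X\to V$. Put $\kappa_0:=x_0^*\kappa_V$, and let $O\subset\rQ_V(X)$ be its $\GL(X)$-orbit. The differential of the orbit map is $y\mapsto[h_V(x_0\,\cdot\,,x_0y\,\cdot\,)]$, which is surjective. So $O$ is open. For a representation $\Pi$ of $P$, put
\[
\Pi^\circ:=\cS(O)\cdot\Pi.
\]
This is a subrepresentation, and $\Pi\mapsto\Pi^\circ$ is exact. We call $\Pi$ \emph{singular} if $\Pi^\circ=0$. Note that $(\omega^+)^\circ=\cS(\Isom(X,V))\otimes\omega$.

The \emph{fibre} of $\Pi$ is its space of twisted $Z$-coinvariants at the character $\kappa_0$. It is a representation of the stabilizer $(G'\times G)\ltimes N$ of $\kappa_0$, where $G'$ is embedded in $\GL(X)$ by means of $x_0$.

\begin{lem}\label{L:mackey}
For any representation $\Lambda$ of $G'$, the fibre of $T^+(\Lambda)$ is $\omega\otimes\Lambda$, with $G\ltimes N$ acting on the first factor only. The functor $\Lambda\mapsto T^+(\Lambda)^\circ$ is exact. The map $\Lambda'\mapsto T^+(\Lambda')^\circ$ is a bijection from the subrepresentations of $\Lambda$ to the $P$-subrepresentations of $T^+(\Lambda)^\circ$.
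\end{lem}
\begin{proof}
The set of $x$ with $x^*\kappa_V=\kappa_0$ is the free orbit $G'x_0$. So the fibre is
\[
(\cS(G'x_0)\otimes\omega\otimes\Lambda)_{G'}\cong\omega\otimes\Lambda.
\]
By \eqref{E:model}, $G'\subset\GL(X)$ acts diagonally, $G$ acts on $\omega$, and $N$ acts on $\omega$ through $\rho_{x_0}$. The image of $\rho_{x_0}$ projects onto $W$, so $N$ acts irreducibly on $\omega$, with only scalar endomorphisms. The subrepresentations of the fibre are therefore the spaces $\omega\otimes\Lambda'$ with $\Lambda'\subset\Lambda$ a subrepresentation.

Finally, representations of $P$ with $\Pi=\Pi^\circ$ are the same as equivariant sheaves on the orbit $O$. Taking the fibre is an equivalence from these to the representations of the stabilizer on which $Z$ acts by $\kappa_0$ \cite[\S2]{BZ1}.
\end{proof}

The next lemma is the main point.

\begin{lem}\label{L:singular}
If $\Lambda$ is interior and $\Pi$ is a singular $G^+$-subquotient of $T^+(\Lambda)$, then $E(\Pi)=0$.
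\end{lem}
\begin{proof}
Write $\Pi=A/B$, and suppose that $E(\Pi)\neq0$. By Lemma \ref{L:down}, $\ev(A)/\ev(B)\neq0$. Evaluation at $0$ transforms under $\GL(X)$ by $\nu^{m/2}$, so $\Pi|_{\GL(X)}$ has the character $\nu^{m/2}$ as a quotient. Since $\Pi$ is a representation of $G^+$, we may conjugate by an element exchanging $X$ and $X^*$. Thus $\Pi|_{\GL(X)}$ also has the quotient $\nu^{-m/2}$. Hence the word
\begin{equation}\label{E:leb}
(\nu^{\frac12-m},\dots,\nu^{-\frac32},\nu^{-\frac12})
\end{equation}
occurs in the representation $\Pi|_{\GL(X)}$.

On the other hand, $\Pi$ is singular, so it is a $P$-subquotient of $T^+(\Lambda)/T^+(\Lambda)^\circ$. This is a quotient of
\[
\cS(\{x\in\Hom_D(X,V)\mid\operatorname{rank}x<m\})\otimes\omega\otimes\Lambda,
\]
on which $\GL(X)$ acts through the first factor. Fibre the stratum of rank $j<m$ over the Grassmannian of kernels. Its contribution is then of the form $\nu^{(m-j)/2}\times\rho_j$, where the character is one of $\GL_{m-j}(D)$ and $\rho_j$ is a representation of $\GL_j(D)$. The word of this character begins with $\nu^{1/2}$.

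So every word of $\Pi|_{\GL(X)}$ contains $\nu^{1/2}$. But \eqref{E:leb} does not, because $q_D^{\,i}\neq1$ for $1\leq i\leq m$. This is a contradiction.
\end{proof}

\begin{lem}\label{L:induced}
Let $\pi\in\Irr(G)$ be interior. Let $\Pi\subset\chi\rtimes\pi$ be a subrepresentation that is isomorphic to a subquotient of some $T^+(\Lambda)$. Then the map $E(\Pi)\to\pi$ given by evaluation at $1$ is injective.
\end{lem}
\begin{proof}
By \eqref{E:shuffle}, if $w_m$ occurs in the piece $(i,b,c)$ of $\rR_X(\chi\rtimes\pi)$, then it is a shuffle of $(\eta_m,\dots,\eta_{m-i+1})$, a word of $\pi$ of length $b$, and $(\eta_1^{-1},\dots,\eta_c^{-1})$.

If $c=0$, the middle word must be $w_b$, so $b=0$. If $c>0$, then \eqref{E:eta} forces $\eta_1^{-1}=\eta_m$, that is, $q_D^{s+m}=1$. So if $q_D^{s+m}\neq1$, then $E(\chi\rtimes\pi)=\pi$ and we are done. This covers $R=\CC$.

Suppose that $q_D^{s+m}=1$. Then $\chi^2=1$ and $\eta_t^{-1}=\eta_{m+1-t}$. If $c>0$, the letter $\eta_m$ cannot be used twice, so $i=0$. The middle word is then $w_b$, so again $b=0$. Hence only the closed and the open orbit contribute, and $E(\chi\rtimes\pi)$ has length two.

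Assume that the lemma fails. Then $\Pi\neq0$, so $E(\Pi)\to\pi$ is surjective by Frobenius reciprocity, and it has a kernel. Thus $C:=(\chi\rtimes\pi)/\Pi$ satisfies $E(C)=0$. By \eqref{E:dual}, $E(C^\vee)=0$. Since $C^\vee\subset\chi\rtimes\pi^\vee$, Frobenius reciprocity gives $C=0$. So $\chi\rtimes\pi$ is a subquotient of $T^+(\Lambda)$.

The functions supported on the open orbit form a $P$-subrepresentation $\cS(N)\otimes\pi$ of $\chi\rtimes\pi$. Its fibre is $\omega\otimes\omega^-\otimes\pi$, with $N$ acting on the first factor and $G$ acting diagonally. By Lemma \ref{L:mackey}, $G$ must act trivially on $\omega^-\otimes\pi$. So it acts by scalars on $\omega^-$, and hence trivially on $W$. We are in the setting of Theorem \ref{T:mod}, where $-1\in G$ acts non-trivially on $W$ unless $U=0$. But $U=0$ and $s\geq0$ force $(s,m)=(0,1)$, and then $q_D^{s+m}=q_D\neq1$. This is a contradiction.
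\end{proof}

\begin{proof}[Proof of Proposition \ref{P:stable}]
(a) Let $\Lambda'\subset\Lambda$ be interior. The kernel of $T^+(\Lambda')\to T^+(\Lambda)$ is singular by Lemma \ref{L:mackey}, so it is killed by $E$ by Lemma \ref{L:singular}. By Lemma \ref{L:down}, $T(\Lambda')\to T(\Lambda)$ is injective.

\smallskip
(b) The map $f$ is surjective, so $\pi$ is interior by Lemma \ref{L:interior}. Let $f^+:T^+(\Lambda)\to\chi\rtimes\pi$ correspond to $f\circ\ev$ under Frobenius reciprocity. Then $f$ is the composite of $E(f^+)$ with $E(\chi\rtimes\pi)\to\pi$.

By Lemma \ref{L:mackey}, $(\ker f^+)^\circ=T^+(\Lambda')^\circ$ for some $\Lambda'\subset\Lambda$. The image of $T^+(\Lambda')$ in $\chi\rtimes\pi$ is then singular, so it is killed by $E$. Hence $f$ vanishes on $T(\Lambda')$, and $\Lambda'=0$. Thus $\ker f^+$ is singular, and $E(f^+)$ is injective. Lemma \ref{L:induced}, applied to the image of $f^+$, shows that $f$ is injective.

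\smallskip
(c) Let $\Pi$ be a representation of $G^+$ for which $\Pi^\circ$ is an irreducible representation of $P$. In the subrepresentation generated by $\Pi^\circ$, every proper subrepresentation is singular. So it has a unique irreducible quotient, which we denote by $\Pi^\flat$.

By Lemma \ref{L:mackey}, this applies to $T^+(\Lambda)$. Put $\tau:=T^+(\Lambda)^\flat$. By Lemmas \ref{L:down} and \ref{L:singular}, $\ev$ descends to a surjection $\rR_X(\tau)\to\chi\boxtimes T(\Lambda)$, and
\begin{equation}\label{E:tau}
E(\tau)\cong T(\Lambda).
\end{equation}
In particular $T(\Lambda)$ is finitely generated. If it is non-zero, it has an irreducible quotient, and (b) shows that it is irreducible.

Let $\tau^-$ be constructed in the same way from $(\omega^+)^-$ and $\Lambda^\vee$. By \eqref{E:dual} and \eqref{E:tau}, it remains to show that $\tau^-\cong\tau^\vee$. Let $\omega^c\subset\omega^+$ be the $G^+$-span of $(\omega^+)^\circ$. Following Li \cite{Li}, consider
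\[
B(\phi\otimes v,\phi^-\otimes v^\vee):=\int_{G'}\la g'\phi,\phi^-\ra\,\la g'v,v^\vee\ra\,dg'
\]
for $\phi\in\omega^c$, $\phi^-\in(\omega^+)^-$, $v\in\Lambda$ and $v^\vee\in\Lambda^\vee$.

If $\phi\in(\omega^+)^\circ$, the integrand is supported in $G'\cap\operatorname{supp}(\phi^-)\operatorname{supp}(\phi)^{-1}$. This set is compact, because $G'$ is closed in $\End_D(V)$. Since $G^+$ commutes with $G'$, the integrand has compact support for all $\phi\in\omega^c$. So $B$ is a $G^+$-invariant pairing between
\[
\Pi_1:=(\omega^c\otimes\Lambda)_{G'}\qquad\text{and}\qquad\Pi_2:=((\omega^+)^-\otimes\Lambda^\vee)_{G'}.
\]
It is non-zero on $\Pi_1^\circ\times\Pi_2^\circ$: take $\phi$ and $\phi^-$ constant on a small neighbourhood of $x_0$, and zero elsewhere.

As $(\omega^c)^\circ=(\omega^+)^\circ$, the map $\Pi_1\to T^+(\Lambda)$ is an isomorphism on the parts $(\cdot)^\circ$. Hence $\Pi_1^\flat\cong\tau$, while $\Pi_2^\flat=\tau^-$. The operators in $\cS(O)$ are self-adjoint for $B$. So a singular subrepresentation of $\Pi_1$ is orthogonal to $\Pi_2^\circ$, and thus to the subrepresentation that $\Pi_2^\circ$ generates. The same holds with the indices exchanged. Therefore $B$ induces a non-zero invariant pairing between $\tau$ and $\tau^-$.
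\end{proof}

\section{\bf Finite length}

We first draw a consequence for the lift from the larger group.

\begin{lem}\label{L:large}
Let $\pi\in\Irr(G)$, and let $\Lambda$ be a non-zero interior quotient of $\Theta(\pi)$ of finite length. Then $\Lambda$ has a unique irreducible quotient, and this quotient occurs exactly once as a composition factor of $\Lambda$.
\end{lem}
\begin{proof}
The surjection $\omega\to\pi\boxtimes\Lambda$ gives a map $T(\Lambda^\vee)\to\pi$. It is non-zero on $T(\Lambda')$ for every non-zero $\Lambda'\subset\Lambda^\vee$, because $\omega\to\pi\boxtimes\Lambda'^\vee$ is surjective. By Proposition \ref{P:stable}(b), $T(\Lambda^\vee)\cong\pi$.

By Proposition \ref{P:stable}(a), exactly one composition factor $\pi'$ of $\Lambda$, counted with multiplicity, has $\Theta(\pi')\neq0$. Every irreducible quotient of $\Lambda$ has this property.
\end{proof}

The following is due to Kudla \cite{K1} for $R=\CC$ in characteristic not $2$.

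\begin{prop}\label{P:finite}
For all $\pi\in\Irr(G)$ and $\pi'\in\Irr(G')$, the representations $\Theta(\pi)$ and $\Theta(\pi')$ have finite length.
\end{prop}
\begin{proof}
We argue by induction on $m$. Lemma \ref{L:kudla} for $\rR_{Y_a}(\omega)$, with $a\geq1$, involves only the pairs $(U_k,V_a)$ with $k\leq a$. The induction hypothesis applies to all of them.

If $\pi'$ is cuspidal, use Proposition \ref{P:stable}(c). Otherwise $\pi'^\vee$ is a quotient of $\rho\rtimes\sigma$, with $\rho\in\Irr(\GL(Y_a))$, $\sigma\in\Irr(\rG(V_a))$ and $a\geq1$. Then $\Theta(\pi')$ is a quotient of
\[
\big(\rR_{Y_a}(\omega)\otimes(\rho\boxtimes\sigma)\big)_{\GL(Y_a)\times\rG(V_a)}.
\]
By Lemma \ref{L:kudla}, this is filtered by quotients of representations $\rho_k\rtimes(\omega_{k,a}\otimes\sigma)_{\rG(V_a)}$, where $\rho_k$ has finite length. These have finite length by induction and (S2).

Now consider $\Theta(\pi)$. By \eqref{E:piece} with $U$ and $V$ exchanged, induction and (S2), each $\rR_{Y_a}(\Theta(\pi))$ with $a\geq1$ has finite length. So in any finite filtration of $\Theta(\pi)$, a bounded number of steps have a non-cuspidal irreducible subquotient.

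At most one step has a cuspidal irreducible subquotient. Indeed, if two steps did, then by (S3) a direct sum of two irreducible cuspidal representations would be a quotient of $\Theta(\pi)$. This contradicts Lemma \ref{L:large}. So $\Theta(\pi)$ has finite length.
\end{proof}

\section{\bf Highest derivatives and theta correspondence}

This section adapts \cite[Propositions 3.1 and 4.1]{GS}, keeping track of all composition factors. Fix $\eta=\eta_t$ with $1\leq t\leq r_V$. Since $2t\leq m$, \eqref{E:eta} gives
\[
\eta^2\neq1,\qquad\eta\neq\eta_0,\qquad\eta\neq\eta_1^{-1}.
\]
Write $E^a$ for the functor attached to the word $(\eta,\dots,\eta)$ of length $a$. For an irreducible representation $\pi$ of $G$ or $G'$, let $\mathrm m_\eta(\pi)$ be the largest $a\geq0$ with $E^a(\pi)\neq0$.

Since $\eta\nu\neq\eta$, the representation $\eta^{\times a}=\eta\times\cdots\times\eta$ of $\GL_a(D)$ is irreducible, by the criterion for products of unlinked segments \cite{MS}. The space $E^a(\eta^{\times a})$ has dimension $a!$.

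\begin{lem}\label{L:derivative}
Let $\pi\in\Irr(G)$ and $a=\mathrm m_\eta(\pi)$. There is $\pi_\eta\in\Irr(\rG(U_a))$ such that $E^a(\pi)\cong\pi_\eta^{\oplus a!}$ and $\pi$ is the unique irreducible subrepresentation of $\eta^{\times a}\rtimes\pi_\eta$. Moreover, $\mathrm m_\eta(\pi^\vee)=a$ and $(\pi^\vee)_\eta\cong(\pi_\eta)^\vee$. The same holds for $G'$.
\end{lem}
\begin{proof}
Let $\eta^{\boxtimes a}\boxtimes\sigma$ be an irreducible quotient of $E^a(\pi)$. Then $\pi\hookrightarrow\eta^{\times a}\rtimes\sigma$, and $E^1(\sigma)=0$ by the maximality of $a$. Since $\eta^{-1}\neq\eta$, \eqref{E:shuffle} shows that the map
\[
\rR_{X_a}(\eta^{\times a}\rtimes\sigma)\to\eta^{\times a}\boxtimes\sigma
\]
becomes an isomorphism after applying $E^a$.

For every non-zero $\Pi\subset\eta^{\times a}\rtimes\sigma$, the Jacquet module $\rR_{X_a}(\Pi)$ maps onto the irreducible target. Hence $E^a(\Pi)=E^a(\eta^{\times a}\rtimes\sigma)\cong\sigma^{\oplus a!}$. In particular, two non-zero subrepresentations cannot intersect trivially. This proves the first assertion with $\pi_\eta:=\sigma$. The second follows from \eqref{E:dual}.
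\end{proof}

Write $\pi\leftrightarrow\pi'$ if $\Hom_{G\times G'}(\omega,\pi\boxtimes\pi')\neq0$, and write $\Theta_a$ for the lifts defined by $\omega_{a,a}$.

\begin{prop}\label{P:reduce}
Let $\pi'\in\Irr(G')$ and $a=\mathrm m_\eta(\pi')$. Then $E^b(\Theta(\pi'))=0$ for $b>a$. If $a\leq r_U$, then
\begin{equation}\label{E:reduce}
E^a(\Theta(\pi'))\cong\Theta_a(\pi'_\eta)^{\oplus a!}.
\end{equation}
The same holds with $G$ and $G'$ exchanged. If $\pi\leftrightarrow\pi'$, then $\mathrm m_\eta(\pi)=a$, $\pi_\eta\leftrightarrow\pi'_\eta$, and
\begin{equation}\label{E:mult}
[\Theta(\pi'):\pi]\leq[\Theta_a(\pi'_\eta):\pi_\eta],\qquad[\Theta(\pi):\pi']\leq[\Theta_a(\pi_\eta):\pi'_\eta].
\end{equation}
\end{prop}
\begin{proof}
Let $b\leq r_U$. Since $\eta\neq\eta_0$, \eqref{E:letter} shows that $E^b$ kills the pieces $J_k$ of $\rR_{X_b}(\omega)$ with $k<b$. So $E^b(\omega)=E^b(J_b)$, and this is zero if $b>r_V$. The functor $E^b$ for $G$ commutes with taking $G'$-coinvariants. Therefore \eqref{E:piece} gives
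\[
E^b(\Theta(\pi'))\cong\big(\omega_{b,b}\otimes E^b(\pi'^\vee)\big)_{\rG(V_b)}.
\]
The first two assertions now follow from Lemma \ref{L:derivative}. With $G$ and $G'$ exchanged, the argument uses $\eta\neq\eta_1^{-1}$ instead.

If $\pi\leftrightarrow\pi'$, then $\pi$ is a quotient of $\Theta(\pi')$, so $\mathrm m_\eta(\pi)\leq a$. The reverse inequality holds by symmetry. Applying $E^a$ to $\Theta(\pi')\twoheadrightarrow\pi$ shows that $\pi_\eta$ is a quotient of $\Theta_a(\pi'_\eta)$. Finally, each occurrence of $\pi$ in $\Theta(\pi')$ contributes $a!$ copies of $\pi_\eta$ to \eqref{E:reduce}. This gives the first inequality of \eqref{E:mult}, and the second is symmetric.
\end{proof}

\section{\bf Proof of Theorems \ref{T:main} and \ref{T:mod}}

By Proposition \ref{P:finite}, every non-zero big theta lift has an irreducible quotient. So it suffices to prove the following statements whenever $\pi\leftrightarrow\pi'$:
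\begin{itemize}
\item[(i)] $\pi$ is the only irreducible quotient of $\Theta(\pi')$, and $[\Theta(\pi'):\pi]=1$;
\item[(ii)] $\pi'$ is the only irreducible quotient of $\Theta(\pi)$, and $[\Theta(\pi):\pi']=1$;
\item[(iii)] $\pi^\vee$ is a quotient of $\Theta^-(\pi'^\vee)$.
\end{itemize}
Indeed, the converse of (iii) follows on replacing $\psi$ by $\psi^{-1}$. We argue by induction on $m$, for $\psi$ and $\psi^{-1}$ together. The case $m=0$ is trivial.

Suppose first that $\pi'$ is interior. Then Proposition \ref{P:stable}(c) gives $\Theta(\pi')\cong\pi$ and $\Theta^-(\pi'^\vee)\cong\pi^\vee$, which proves (i) and (iii). By Lemma \ref{L:interior}, $\pi$ is interior, and hence so is $\Theta(\pi)$. Lemma \ref{L:large} with $\Lambda=\Theta(\pi)$ proves (ii).

Now suppose that $\pi'$ is not interior. Then $w_t$ occurs in $\pi'$ for some $1\leq t\leq r_V$. Put $\eta:=\eta_t$, so that $a:=\mathrm m_\eta(\pi')>0$. The pair $(U_a,V_a)$ satisfies the induction hypothesis, and $\pi_\eta\leftrightarrow\pi'_\eta$ by Proposition \ref{P:reduce}.

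Let $\sigma$ be any irreducible quotient of $\Theta(\pi')$. Then $\mathrm m_\eta(\sigma)=a$ and $\sigma_\eta\leftrightarrow\pi'_\eta$. By induction $\sigma_\eta\cong\pi_\eta$, and so $\sigma\cong\pi$ by Lemma \ref{L:derivative}. The multiplicity is one by \eqref{E:mult} and induction. This proves (i), and (ii) is proved in the same way.

By induction, $\Theta_a^-((\pi'_\eta)^\vee)$ is non-zero, with unique irreducible quotient $(\pi_\eta)^\vee$. By \eqref{E:reduce} for $\omega^-$, it follows that $\Theta^-(\pi'^\vee)\neq0$. Let $\sigma$ be an irreducible quotient of it. Proposition \ref{P:reduce} for $\omega^-$ gives $\mathrm m_\eta(\sigma)=a$ and $\sigma_\eta\cong(\pi_\eta)^\vee\cong(\pi^\vee)_\eta$. Hence $\sigma\cong\pi^\vee$ by Lemma \ref{L:derivative}. This proves (iii), and completes the proof of both theorems. \qed

\end{document}
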